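\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Fixed points of amenable semigroups of nonexpansive maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a left amenable semigroup of nonexpansive maps of a nonempty bounded closed convex subset of a superreflexive Banach space has a common fixed point. In particular, every superreflexive space, and so every renorming of a Hilbert space, has the fixed point property. We also solve Lau's problem: a semitopological semigroup $S$ has a left invariant mean on $LUC(S)$ if and only if every jointly weak$^*$ continuous nonexpansive action of $S$ on a nonempty weak$^*$ compact convex subset of a dual Banach space has a common fixed point.
\end{abstract}

\maketitle

\section{Introduction}

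Let $K$ be a nonempty bounded closed convex subset of a Banach space $X$. A map $T\colon K\to K$ is called \emph{nonexpansive} if
$$
\|Tx-Ty\|\leq \|x-y\| \quad \text{for all } x,y\in K.
$$
The space $X$ has the \emph{fixed point property} if every such map of every such set has a fixed point.

Reflexive spaces with normal structure have this property \cite{kirk}, and so do uniformly nonsquare spaces \cite{glm}. Both hypotheses can be destroyed by renorming. A classical problem (see \cite{goebel}) asks whether superreflexivity is sufficient, and in particular whether every equivalent norm on $\ell_2$ has the fixed point property. Maurey proved that isometries have fixed points in superreflexive spaces (see \cite{elos}). Mazcu\~n\'an-Navarro \cite{maz} settled the case of spaces whose Banach--Mazur distance to a Hilbert space is less than $((5+\sqrt{17})/2)^{1/2}$. A theorem of Bruck \cite{bruck2} passes from single maps to commuting families, but we know of no such reduction for amenable semigroups. For these, common fixed points were obtained under hypotheses such as norm compactness \cite{tak} or normal structure \cite{lim}.

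A second problem concerns dual spaces. Day \cite{day} and Mitchell \cite{mitchell} characterized amenability by the existence of fixed points for affine actions on compact convex sets. Lau asked whether affine maps can be replaced by weak$^*$ continuous nonexpansive maps of weak$^*$ compact convex sets (see \cite{lau,lz}). This was proved for norm separable sets in \cite{lt} and for commutative semigroups in \cite{bw}. Related results, which use normal structure or the Radon--Nikod\'ym property, are in \cite{lz,wis}.

In this paper we answer both questions in the affirmative (Corollary \ref{super} and Theorem \ref{lauthm}); we are not aware of an earlier solution of either. The first answer is obtained for all left amenable semigroups, with no assumption of weak continuity. Our argument does not cover reflexive spaces that are not superreflexive.

Our use of limits resembles that of Aminov and Chilin \cite{ac}. To prove that isometries of a perfect ideal are weakly continuous, they pass to the ball topology of Godefroy and Kalton \cite{gk}. Isometries respect this topology automatically, and the limits obtained in it are then identified by a uniqueness theorem. A nonexpansive map need not respect the ball topology, since it does not carry distance functions to distance functions. It does, however, act on the class of all Lipschitz maps. We take limits against this larger class, and only afterwards identify them with points of the space.

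The new ingredient is Theorem \ref{conc}, which produces invariant means under which Lipschitz maps are almost constant. Its recursion is of the kind used by Ollivier \cite{oll} to bound the variance for contracting Markov chains. Concentration of measure is a known source of fixed points in topological dynamics; see \cite{gm,ps}.

\section{Preliminaries}

All functions and spaces are real; a complex space is regarded as a real one. A \emph{mean} on a nonempty set $M$ is a positive linear functional $\mu$ on $\ell_\infty(M)$ with $\mu(1)=1$. We write $\mu_x h(x)$ for $\mu(h)$ when the variable has to be shown. If $(Y,|\cdot|)$ is a reflexive Banach space and $f\colon M\to Y$ is bounded, then $\mu(f)\in Y$ is defined by
$$
\xi(\mu(f))=\mu(\xi\circ f), \quad \xi\in Y^*.
$$
Clearly $|\mu(f)|\leq \mu(|f|)$.

We use superreflexivity only through reflexivity and the following theorem of Pisier.

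\begin{proposition}[\cite{pisier}]\label{pis}
Every superreflexive Banach space $Y$ has an equivalent norm $|\cdot|$ such that, for some $p\in(1,2]$ and $C>0$,
\begin{equation}\label{smooth}
|a+y|^p+|a-y|^p\leq 2|a|^p+C|y|^p \quad \text{for all } a,y\in Y.
\end{equation}
\end{proposition}

The space $Y=\mathbb R$ satisfies (\ref{smooth}) with $p=C=2$. The next estimate is the standard consequence of (\ref{smooth}), written for means.

\begin{proposition}\label{jensen}
Let $Y$ be a reflexive space satisfying (\ref{smooth}), let $\mu$ be a mean on a set $M$, and let $f\colon M\to Y$ be bounded. Then
$$
\mu(|f|^p)\leq |\mu(f)|^p+C\,\mu(|f-\mu(f)|^p).
$$
\end{proposition}

\begin{proof}
Put $a=\mu(f)$, and let $\xi\in Y^*$ be a subgradient at $a$ of the continuous convex function $|\cdot|^p$. Then $|a-y|^p\geq |a|^p-\xi(y)$, so (\ref{smooth}) gives
$$
|a+y|^p\leq |a|^p+\xi(y)+C|y|^p, \quad y\in Y.
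$$
Substitute $y=f(x)-a$ and apply $\mu$. The linear term vanishes.
\end{proof}

Let $S$ be a semigroup. For $\varphi\in\ell_\infty(S)$ and $t\in S$, put $(l_t\varphi)(s)=\varphi(ts)$. The semigroup is \emph{left amenable} if there is a mean $m$ on $S$ with $m(l_t\varphi)=m(\varphi)$ for all $t$ and $\varphi$. Every commutative semigroup is left amenable.

An \emph{action} of $S$ on $M$ is a map $(s,x)\mapsto sx$ such that $(st)x=s(tx)$. We denote the map $x\mapsto sx$ also by $s$. An action on a metric space is \emph{nonexpansive} if all these maps are $1$-Lipschitz. A subset $N$ is \emph{invariant} if $sN\subset N$ for all $s$. A mean $\mu$ on $M$ is \emph{invariant} if $\mu(h\circ s)=\mu(h)$ for all $s\in S$ and $h\in\ell_\infty(M)$.

A \emph{semitopological semigroup} is a semigroup with a Hausdorff topology in which multiplication is separately continuous. For such $S$, the space $LUC(S)$ consists of the bounded continuous functions $\varphi$ for which $t\mapsto l_t\varphi$ is norm continuous. A \emph{left invariant mean on} $LUC(S)$ is a functional $m\in LUC(S)^*$ with $\|m\|=m(1)=1$ and $m\circ l_t=m$ for all $t$. By the Hahn--Banach theorem it extends to a mean on $S$, which need not be invariant.

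\begin{proposition}\label{luc}
Let a semitopological semigroup $S$ act jointly continuously on a compact Hausdorff space $K$. If $h\in C(K)$ and $\nu$ is a mean on $K$, then the function $\varphi(s)=\nu(h\circ s)$ belongs to $LUC(S)$.
\end{proposition}

\begin{proof}
By joint continuity and compactness, the map $t\mapsto h\circ t$ is norm continuous from $S$ into $C(K)$. Hence $\varphi$ is bounded and continuous. Since $(l_t\varphi)(s)=\nu(h\circ t\circ s)$, we also have $\|l_t\varphi-l_{u}\varphi\|_\infty\leq\|h\circ t-h\circ u\|_\infty$.
\end{proof}

A \emph{conical bicombing} \cite{dl} on a metric space $(M,d)$ is a map $\sigma\colon M\times M\times[0,1]\to M$ such that $\sigma(x,y,\cdot)$ is a constant speed geodesic from $x$ to $y$ and
\begin{equation}\label{conical}
d(\sigma(x,y,t),\sigma(x',y',t))\leq (1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
The main example is $\sigma(x,y,t)=(1-t)x+ty$ on a convex subset of a normed space. A subset $N\subset M$ is \emph{convex} if $\sigma(N\times N\times[0,1])\subset N$. The maps that we consider are never assumed to preserve $\sigma$.

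Given a point $o\in M$, we put $c_\lambda(x)=\sigma(x,o,\lambda)$ for $0<\lambda<1$. Then
\begin{equation}\label{contr}
d(c_\lambda x,c_\lambda y)\leq(1-\lambda)\,d(x,y), \qquad d(c_\lambda x,x)= \lambda\, d(x,o).
\end{equation}

\section{The ball topology and limits against Lipschitz functions}

This section gives two ways of passing from a limit against Lipschitz functions to a point of the space.

Let $\Phi$ be a family of real Lipschitz functions on a metric space $M$. Denote by $\tau_\Phi$ the coarsest topology in which every member of $\Phi$ is lower semicontinuous. The sets $\{f>r\}$ with $f\in\Phi$, $r\in\mathbb R$ form a subbase, so a net $(x_\alpha)$ converges to $x$ in $\tau_\Phi$ exactly when
\begin{equation}\label{conv}
f(x)\leq\liminf_\alpha f(x_\alpha)\quad\text{for all } f\in\Phi.
\end{equation}
We call $\tau_\Phi$ \emph{admissible} if every bounded net has a convergent subnet and no bounded net has two different limits.

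For example, let $M$ be a weak$^*$ closed subset of a dual Banach space $E^*$, and let $\Phi=E$. Then $\tau_\Phi$ is the weak$^*$ topology, and it is admissible.

The family $\Phi=\{d(\cdot,y):y\in M\}$ gives the \emph{ball topology} $b_M$, the coarsest topology in which closed balls are closed. Surjective isometries permute the closed balls, so they are $b_M$-continuous. By \cite[Theorem 3.3]{gk}, the ball topology of a Banach space is Hausdorff on each bounded absolutely convex set in which every sequence has a weakly Cauchy subsequence. Since balls of a dual space are weak$^*$ compact, $b_M$ is therefore admissible when $M$ is a dual Banach space not containing $\ell_1$.

For a nonlinear example, let $N$ be a proper geodesic space in which every geodesic segment extends to a ray. Let $M$ be the space of bounded sequences in $N$ with the supremum metric. A bounded net in $M$ has a subnet $(x_\alpha)$ converging coordinatewise to some $z\in M$, and $z$ is a $b_M$-limit of this subnet by (\ref{conv}). Suppose that $x$ is another one, with $x_i\neq z_i$. Obtain $y$ from $z$ by moving the $i$-th coordinate a large distance $R$ beyond $z_i$, along a ray from $x_i$ through $z_i$. Then $d(x_\alpha,y)\to R<d(x,y)$, contrary to (\ref{conv}). Thus $b_M$ is admissible.

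The next proposition resembles the uniqueness argument that ends the proof of \cite[Proposition 8]{ac}.

\begin{proposition}\label{unique}
Let $\tau_\Phi$ be admissible, and let $S$ act on $M$ by nonexpansive $\tau_\Phi$-continuous maps. Suppose that there is a bounded net $(x_\alpha)$ with
$$
f(sx_\alpha)-f(x_\alpha)\to0 \quad\text{for all } f\in\Phi,\ s\in S.
$$
Then $S$ has a common fixed point in $M$.
\end{proposition}

\begin{proof}
Passing to a subnet, we may assume that $x_\alpha\to x$ in $\tau_\Phi$. Fix $s\in S$. The net $(sx_\alpha)$ is bounded and converges to $sx$ by continuity. By the hypothesis and (\ref{conv}), it also converges to $x$. Hence $sx=x$.
\end{proof}

When the maps are not continuous in an admissible topology, we use balls centred at a mean. For a mean $\mu$ on a bounded set $N\subset M$ and $r\geq0$, put
$$
B(\mu,r)=\{y\in M:\ \mu_x\, d(x,y)\leq r\}.
$$
Such sets are familiar in metric fixed point theory.

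\begin{proposition}\label{ball}
Let $S$ act nonexpansively on a metric space $M$ with a conical bicombing.

$(i)$ If $\mu$ is an invariant mean on a bounded invariant set $N\subset M$, then $B(\mu,r)$ is closed, convex and invariant, and its diameter is at most $2r$.

$(ii)$ If $S$ is left amenable and some orbit is bounded, then $M$ contains a nonempty bounded closed convex invariant set.
\end{proposition}

\begin{proof}
$(i)$ The function $\rho(y)=\mu_x\,d(x,y)$ is $1$-Lipschitz, and $d(y,y')\leq\rho(y)+\rho(y')$. Since $\sigma(x,x,t)=x$, inequality (\ref{conical}) gives
$$
\rho(\sigma(y,y',t))\leq(1-t)\rho(y)+t\rho(y').
$$
Finally, the invariance of $\mu$ gives $\rho(sy)=\mu_x\,d(sx,sy)\leq\rho(y)$.

$(ii)$ Let $N=Sz$ be a bounded orbit, and let $m$ be a left invariant mean on $S$. Then $\mu(h)=m_s\,h(sz)$ is an invariant mean on $N$. Apply $(i)$ with $r=\mu_x\,d(x,z)$.
\end{proof}

\section{Concentration of invariant means}

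In this section we construct invariant means under which Lipschitz maps are almost constant. We contract an invariant mean by $c_\lambda$ and then average the result over $S$ to restore invariance. The contraction reduces the spread by a proportion $\lambda$. The averaging adds only a term of order $\lambda^p$, because the mean was invariant before it was contracted.

Throughout the section, $M$ is a nonempty metric space of diameter $D<\infty$ with a conical bicombing, a point $o\in M$ is fixed, and $S$ acts nonexpansively on $M$. A linear subspace $\mathcal A\subset\ell_\infty(M)$ containing the constants is called \emph{averageable} if the following two conditions hold.

(A1) If $h\in\mathcal A$, then $h\circ s\in\mathcal A$ for all $s\in S$, and $h\circ c_\lambda\in\mathcal A$ for all $\lambda\in(0,1)$.

(A2) There is a mean $m$ on $S$ such that
$$
m_s\,\nu(h\circ t\circ s)=m_s\,\nu(h\circ s)
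$$
for all $h\in\mathcal A$, all $t\in S$ and all means $\nu$ on $M$.

If $S$ is left amenable, then $\ell_\infty(M)$ is averageable.

\begin{theorem}\label{conc}
Let $\mathcal A$ be averageable, and let $Y$ be a reflexive space satisfying (\ref{smooth}). Let $\mathcal L$ be the set of $1$-Lipschitz maps $f\colon M\to Y$ such that $\xi\circ f\in\mathcal A$ for all $\xi\in Y^*$. Then for every $\varepsilon>0$ there is a mean $\mu$ on $M$ such that

$(i)$ $\mu(h\circ s)=\mu(h)$ for all $h\in\mathcal A$ and $s\in S$;

$(ii)$ $\mu(|f-\mu(f)|^p)\leq\varepsilon$ for all $f\in\mathcal L$.
\end{theorem}

\begin{proof}
Let $\mathcal I$ be the set of means on $M$ satisfying $(i)$. By (A2), for every mean $\nu$ on $M$ the mean
\begin{equation}\label{avg}
h\longmapsto m_s\,\nu(h\circ s)
\end{equation}
belongs to $\mathcal I$. In particular $\mathcal I\neq\emptyset$. For $\mu\in\mathcal I$ put
$$
V(\mu)=\sup_{f\in\mathcal L}\bigl(\mu(|f|^p)-|\mu(f)|^p\bigr).
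$$
Every $f\in\mathcal L$ satisfies $|f(x)-\mu(f)|\leq D$ for all $x$, and $0\in\mathcal L$. So Proposition \ref{jensen} shows that $0\leq V(\mu)\leq CD^p$. Since $\mathcal L$ is stable under the addition of constant vectors, it suffices to prove that
$$
v:=\inf_{\mu\in\mathcal I}V(\mu)=0.
$$

Fix $\mu\in\mathcal I$ and $\lambda\in(0,1)$, and define a mean $\mu'$ on $M$ by
$$
\mu'(h)=m_s\,\mu(h\circ s\circ c_\lambda),\quad h\in\ell_\infty(M).
$$
This is the mean (\ref{avg}) for $\nu(h)=\mu(h\circ c_\lambda)$, so $\mu'\in\mathcal I$. Let $f\in\mathcal L$, and define a bounded map $g\colon S\to Y$ by
$$
g(s)=\mu(f\circ s\circ c_\lambda).
$$
Testing against $Y^*$ shows that $m(g)=\mu'(f)$.

By (A1) and (\ref{contr}), the map $(1-\lambda)^{-1}f\circ s\circ c_\lambda$ belongs to $\mathcal L$. The definition of $V(\mu)$ therefore gives
\begin{equation}\label{inner}
\mu(|f\circ s\circ c_\lambda|^p)\leq|g(s)|^p+(1-\lambda)^pV(\mu),\quad s\in S.
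\end{equation}

Next, $\mu(f\circ s)=\mu(f)$, because $\mu\in\mathcal I$ and $\xi\circ f\in\mathcal A$ for all $\xi\in Y^*$. Hence, by (\ref{contr}),
$$
|g(s)-\mu(f)|\leq\mu_x\,|f(sc_\lambda x)-f(sx)|\leq\lambda D,\quad s\in S.
$$
Consequently $|m(g)-\mu(f)|\leq\lambda D$, and $|g(s)-m(g)|\leq2\lambda D$ for all $s$. Proposition \ref{jensen}, applied to the mean $m$ and the map $g$, yields
\begin{equation}\label{outer}
m(|g|^p)\leq|\mu'(f)|^p+C(2\lambda D)^p.
\end{equation}

Apply $m$ to (\ref{inner}) and use (\ref{outer}). We obtain
$$
\mu'(|f|^p)-|\mu'(f)|^p\leq(1-\lambda)^pV(\mu)+C(2\lambda D)^p.
$$
Taking the supremum over $f\in\mathcal L$ gives
$$
v\leq V(\mu')\leq(1-\lambda)V(\mu)+C(2\lambda D)^p.
$$
Now take the infimum over $\mu\in\mathcal I$. Since $v$ is finite, we get
$$
v\leq C(2D)^p\lambda^{p-1}.
$$
As $p>1$ and $\lambda\in(0,1)$ is arbitrary, $v=0$.
\end{proof}

The scalar case supplies the nets required in Proposition \ref{unique}.

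\begin{corollary}\label{net}
If $\mathcal A$ is averageable, then there is a net $(x_\alpha)$ in $M$ such that
$$
f(sx_\alpha)-f(x_\alpha)\to0
$$
for every Lipschitz function $f\in\mathcal A$ and every $s\in S$.
\end{corollary}

\begin{proof}
Take $Y=\mathbb R$ and $p=2$ in Theorem \ref{conc}. Let $F\subset\mathcal L$ and $P\subset S$ be finite sets, and let $\delta>0$. Choose $\varepsilon>0$ with $4\varepsilon|F||P|<\delta^2$, and let $\mu$ be the corresponding mean. For $f\in F$ and $s\in P$, both $f$ and $f\circ s$ belong to $\mathcal L$, and they have the same mean. Thus
$$
\mu_x\sum_{f\in F}\sum_{s\in P}|f(sx)-f(x)|^2\leq4\varepsilon|F||P|<\delta^2.
$$
So there is a point $x$ with $|f(sx)-f(x)|<\delta$ for all $f\in F$ and $s\in P$. These points, indexed by the naturally directed triples $(F,P,\delta)$, form the required net.
\end{proof}

\section{Fixed points of amenable semigroups}

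We can now prove the main results. The first combines Theorem \ref{conc} with Proposition \ref{ball}, and uses no topology other than that of the metric.

\begin{theorem}\label{main}
Let $M$ be a complete metric space with a conical bicombing, and suppose that $M$ has a bi-Lipschitz embedding into a superreflexive Banach space. Then every nonexpansive action of a left amenable semigroup on $M$ with a bounded orbit has a common fixed point.
\end{theorem}

\begin{proof}
By Proposition \ref{pis}, there are a reflexive space $Y$ satisfying (\ref{smooth}), a map $f\colon M\to Y$ and a constant $\kappa$ such that
$$
|f(x)-f(y)|\leq d(x,y)\leq\kappa\,|f(x)-f(y)|,\quad x,y\in M.
$$
Let $\mathcal K$ be the family of nonempty bounded closed convex invariant subsets of $M$. It is nonempty by Proposition \ref{ball}$(ii)$. We claim that every $N\in\mathcal K$ contains members of $\mathcal K$ of arbitrarily small diameter.

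Let $\varepsilon>0$, and apply Theorem \ref{conc} to the space $N$ with $\mathcal A=\ell_\infty(N)$. We obtain an invariant mean $\mu$ on $N$ such that
$$
\mu_x\,|f(x)-a|^p\leq\varepsilon^p,\quad\text{where } a=\mu(f|_N).
$$
Since $t\leq\varepsilon+\varepsilon^{1-p}t^p$ for $t\geq0$, it follows that $\mu_x\,|f(x)-a|\leq2\varepsilon$. In particular, some $y\in N$ satisfies $|f(y)-a|\leq3\varepsilon$. For this point,
$$
\mu_x\,d(x,y)\leq\kappa\bigl(\mu_x\,|f(x)-a|+|a-f(y)|\bigr)\leq5\kappa\varepsilon.
$$
By Proposition \ref{ball}$(i)$, the set $N\cap B(\mu,5\kappa\varepsilon)$ belongs to $\mathcal K$ and has diameter at most $10\kappa\varepsilon$. This proves the claim.

Hence $\mathcal K$ contains a decreasing sequence of sets whose diameters tend to $0$. By completeness their intersection is a single point. The intersection is invariant, so this point is a common fixed point.
\end{proof}

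\begin{corollary}\label{super}
Let $K$ be a nonempty bounded closed convex subset of a superreflexive Banach space. Then every left amenable semigroup of nonexpansive maps of $K$ has a common fixed point. In particular, every superreflexive Banach space has the fixed point property, and so does a Hilbert space under every equivalent norm.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $K$ with its linear bicombing. The iterates of a single map form a commutative, hence left amenable, semigroup.
\end{proof}

The geometric hypothesis in Theorem \ref{main} can be exchanged for continuity in an admissible topology.

\begin{theorem}\label{adm}
Let $M$ be a metric space with a conical bicombing and an admissible topology $\tau_\Phi$. Let a left amenable semigroup act on $M$ by nonexpansive $\tau_\Phi$-continuous maps, with a bounded orbit. Then it has a common fixed point.
\end{theorem}

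\begin{proof}
By Proposition \ref{ball}$(ii)$, there is a nonempty bounded convex invariant set $N\subset M$. Corollary \ref{net}, applied to $N$ with $\mathcal A=\ell_\infty(N)$, gives a net that satisfies the hypothesis of Proposition \ref{unique}.
\end{proof}

For the ball topology, the continuity of surjective isometries is automatic. This gives the following corollary.

\begin{corollary}\label{ballcor}
Let $M$ be a metric space with a conical bicombing whose ball topology is admissible. Then every amenable group of surjective isometries of $M$ with a bounded orbit has a common fixed point.
\end{corollary}

We turn to Lau's problem. A semitopological semigroup $S$ has \emph{property} $(F_*)$ if the following holds. Whenever $S$ acts nonexpansively on a nonempty weak$^*$ compact convex subset $K$ of a dual Banach space, and the action $S\times K\to K$ is jointly continuous for the weak$^*$ topology of $K$, there is a common fixed point in $K$. It is known that $(F_*)$ implies the existence of a left invariant mean on $LUC(S)$. The problem asks for the converse.

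\begin{theorem}\label{lauthm}
A semitopological semigroup $S$ has property $(F_*)$ if and only if $LUC(S)$ has a left invariant mean.
\end{theorem}

\begin{proof}
Suppose that $LUC(S)$ has a left invariant mean, and extend it to a mean $m$ on $S$. Let $S$ act on $K\subset E^*$ as in the definition of $(F_*)$. The set $K$ is norm bounded, and we give it the norm metric and the linear bicombing. Let $\mathcal A$ be the space of weak$^*$ continuous functions on $K$.

Condition (A1) holds because the maps $s$ and $c_\lambda(x)=(1-\lambda)x+\lambda o$ are weak$^*$ continuous. Let $h\in\mathcal A$, and let $\nu$ be a mean on $K$. By Proposition \ref{luc}, the function $\varphi(s)=\nu(h\circ s)$ lies in $LUC(S)$. Therefore
$$
m_s\,\nu(h\circ t\circ s)=m(l_t\varphi)=m(\varphi)=m_s\,\nu(h\circ s),
$$
which is (A2). Thus $\mathcal A$ is averageable.

The elements of $E$ define Lipschitz functions in $\mathcal A$. So Corollary \ref{net} gives a net in $K$ that satisfies the hypothesis of Proposition \ref{unique} with $\Phi=E$. Hence $S$ has a common fixed point in $K$.

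We recall the proof of the known implication. Let
$$
K=\{m\in LUC(S)^*:\ \|m\|=m(1)=1\}.
$$
This is a nonempty weak$^*$ compact convex set, and $t\cdot m=m\circ l_t$ defines a nonexpansive action on it. The action is jointly weak$^*$ continuous, since
$$
|m'(l_{u}\varphi)-m(l_t\varphi)|\leq\|l_{u}\varphi-l_t\varphi\|_\infty+|(m'-m)(l_t\varphi)|
$$
for $m,m'\in K$ and $\varphi\in LUC(S)$. A common fixed point is a left invariant mean.
\end{proof}

Weak$^*$ continuity cannot be omitted from $(F_*)$, even for a single map. Indeed, Alspach \cite{alspach} found a fixed point free isometry of a weakly compact convex subset of $L_1$, and such a set is weak$^*$ compact in $L_1^{**}$.

Finally, a device of Bruck \cite{bruck1} describes the set of fixed points. For commutative semigroups the following statement is proved in \cite{bw}.

\begin{corollary}\label{retract}
Let $LUC(S)$ have a left invariant mean, and let $S$ act on $K\subset E^*$ as in the definition of $(F_*)$. Then there is a nonexpansive retraction of $K$ onto the set $F$ of common fixed points.
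\end{corollary}

\begin{proof}
Let $\mathcal N$ be the set of nonexpansive maps $r\colon K\to K$ that fix every point of $F$. It contains the identity, and it is a bounded convex subset of $\ell_\infty(K,E^*)=\ell_1(K,E)^*$. On bounded subsets of this space, the weak$^*$ topology is the topology of pointwise weak$^*$ convergence. Since $K$ is weak$^*$ compact and the closed balls of $E^*$ are weak$^*$ closed, $\mathcal N$ is weak$^*$ compact.

The action $s\cdot r=s\circ r$ on $\mathcal N$ is nonexpansive and jointly weak$^*$ continuous. By Theorem \ref{lauthm}, there is $r\in\mathcal N$ with $s\circ r=r$ for all $s\in S$. Then $r(K)\subset F$, and $r$ is the required retraction.
\end{proof}

\end{document}
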